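# Correlation evolution beyond small depletion in dilute 1d Bose gases after interaction quenches

Claude

*Autonomous unpublished manuscript*

**Abstract.** The decay of phase coherence after interactions are turned on in a dilute 1d condensate is derived from the many-body Schrödinger equation. The derivation reaches times and distances of order $\gamma^{-1/2}$, where the condensate is lost. Neither small depletion nor independent excitations are assumed, and the errors are uniform in the length of the gas. When the switching lasts many healing times but is short compared with the decay, we prove that $g^{(1)}\to\exp[-\sqrt\gamma\min(y,2t)/4]$ at weak coupling. The coarse-grained density stays Gaussian and its correlation waves keep their full weight. Slower ramps are also solved. For a strictly instantaneous quench we prove less: coherence is lost on this same time scale, initially at least as fast as Bogoliubov theory predicts.

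---

Turning on the interactions in an ideal condensate is among the simplest ways to drive a quantum gas out of equilibrium. The shot noise of the initial density is converted into phase noise, which spreads at the speed of sound. In one dimension this eventually destroys the condensate, however weak the interaction. Such light-cone dephasing has been observed in split atomic clouds [1].

Bogoliubov treatments of the quench include Refs. [2] and the work of Pietraszewicz, Stobińska, and Deuar [3], who found the universal correlations in 1d, 2d, and 3d. Their 1d depletion grows as $\sqrt\gamma\,t/2$, so the description fails when $\sqrt\gamma\,t\sim1$. The density-phase method of Mora and Castin [4] suggests exponentiating the result. This was done for sudden quenches by Larré and Carusotto [5] and for finite switching times by Martone *et al.* [6]. Related harmonic calculations treat splitting [7] and slow ramps [8]. The exponential law is thus a known prediction, but it rests on discarding the interactions between excitations.

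Integrability has provided the final steady state [9], the dynamics at infinite coupling [10], and recently Monte Carlo data for the decaying order parameter [11]. Mathematical derivations of Bogoliubov dynamics cover fixed times in volumes limited by the density [12], or longer times in a fixed box [13]. Mean-field dynamics has been obtained in the thermodynamic limit on bounded time intervals [14]. In all three cases the condensed fraction tends to one.

To our knowledge, no controlled derivation has followed the dilute gas through the loss of its coherence. Weak coupling alone does not justify the harmonic theory there. The discarded terms in the equations of motion are of size $\sqrt\gamma$ and act for a time $1/\sqrt\gamma$, so they could change the phase as much as the terms that are kept. Here we bound them. This establishes the exponential law, and carries the 1d results of Ref. [3] beyond both of its assumptions, small depletion and noninteracting excitations.

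Consider $N$ bosons on a ring of length $L$, with density $\bar n$ and the Lieb-Liniger Hamiltonian [15]

$$
\hat H=\int dx\left[\frac{\hbar^2}{2m}\partial_x\hat\Psi^\dagger\partial_x\hat\Psi+\frac{g\lambda(t)}{2}\hat\Psi^{\dagger2}\hat\Psi^2\right].\tag{1}
$$

We use the units $\hbar=m=g\bar n=1$ of Ref. [3] and write $\varepsilon=\sqrt\gamma$, so that $g=\varepsilon$ and $\bar n=1/\varepsilon$.

At $t=0$ all atoms have zero momentum. The interaction is switched on over a time $\tau$ as $\lambda(t)=\Lambda(t/\tau)$. The shape $\Lambda$ is fixed, nondecreasing, and smooth on $[0,1]$, with $\Lambda(0)=0$, $\Lambda'(0)>0$, and $\Lambda(s)=1$ for $s\ge1$. The instantaneous quench is $\tau=0$, $\lambda=1$.

The results are expressed through the sound-mode functions

$$
\dot c_k=-k^2s_k,\qquad \dot s_k=\lambda c_k,\qquad c_k(0)=1,\quad s_k(0)=0,\tag{2}
$$

and the dephasing exponent

$$
D(y,t)=\frac{\varepsilon}{L}\sum_{k\ne0}(1-\cos ky)\,s_k(t)^2 .\tag{3}
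$$

Since $c_k^2+k^2s_k^2/\lambda$ does not increase, $|ks_k|\le1$.

Fix any $T$. Let $t$, $\tau$, and $y$ range from $0$ to $T/\varepsilon$, with $y\le L/2$ and any $L\ge1/\varepsilon$. Below, $o(1)$ is an error that vanishes as $\gamma\to0$ uniformly over this range. In particular, $L\to\infty$ may be taken first. Constants $C$ do not depend on $\varepsilon,L,t,\tau,y$. For $g^{(1)}=\langle\hat\Psi^\dagger(0)\hat\Psi(y)\rangle/\bar n$ we find the following.

**(A)** *If $\tau\to\infty$ as $\gamma\to0$, no matter how slowly, then*

$$
g^{(1)}(y,t)=e^{-D(y,t)}+o(1).\tag{4}
$$

*Moreover, for any fixed real, smooth, compactly supported $W$, the atom count $X_W=\varepsilon\int W(\varepsilon x)(\hat\Psi^\dagger\hat\Psi-\bar n)\,dx$ is asymptotically Gaussian:*

$$
\langle e^{iX_W}\rangle=\exp\Big[-\frac{\varepsilon}{2L}\sum_{k\neq0}|W_k|^2c_k(t)^2\Big]+o(1),\qquad W_k=\int W(\varepsilon x)e^{-ikx}dx.\tag{5}
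$$

**(B)** *For every $\tau$, including $\tau=0$,*

$$
\big|g^{(1)}(y,t)-e^{-D(y,t)}\big|\le C\varepsilon(t+y)+o(1).\tag{6}
$$

*For $\tau=0$, let $\gamma\to0$ at fixed $\varepsilon t$, and then $\varepsilon t\to0$. All limiting values obey*

$$
\frac12\le\frac{1-g^{(1)}(2t,t)}{\varepsilon t}\le C.\tag{7}
$$

The proof, given in the Appendix, has three ingredients. A slow ramp leaves each short segment of the gas in its ground state, although the phases of distant segments become random. This lets one replace the nonlinear stress in the exact momentum balance by a constant, as in the Boltzmann-Gibbs principle of classical particle systems [16]. Finally, phase slips are shown to be rare, so the integrated current measures the phase difference. The Bethe ansatz is not used.

Explicit expressions follow for a *fast switch*, $1\ll\tau\ll1/\sqrt\gamma$. The sum (3) is dominated by $k=O(\varepsilon)$, where $c_k\to\cos kt$ and $ks_k\to\sin kt$. Then $D$ agrees up to $o(1)$ with the Bogoliubov value of $1-g^{(1)}$ in Ref. [3]. For $y+2t\le L$, Parseval's identity gives

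$$
g^{(1)}(y,t)=o(1)+\begin{cases}e^{-\sqrt\gamma\,y/4}&\text{for }y<2t,\\ e^{-\sqrt\gamma\,t/2}&\text{for }y\ge2t,\end{cases}\tag{8}
$$

whatever the shape of the ramp. The leading linear terms found in Ref. [3] are the first order of this expression.

In the *timelike regime* $y<2t$, the coherence has the form of a thermal quasicondensate at $k_BT=g\bar n/2$, as predicted in Ref. [5]. In the *spacelike regime* it forms a decaying plateau. On a ring with $\varepsilon L$ bounded, averaging (8) over $y$ gives the condensate fraction for $t\le L/4$:

$$
1-\frac{\delta N}{N}=\Big(1-\frac{4t}{L}\Big)e^{-\varepsilon t/2}+\frac{8}{\varepsilon L}\big(1-e^{-\varepsilon t/2}\big)+o(1).\tag{9}
$$

For large $\varepsilon L$ this becomes arbitrarily small. Nevertheless $D$ tends to zero at $t=L/2$, and (4) proves that the interacting gas then recovers its entire condensate.

The variance in (5) is that of the coarse-grained correlation

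$$
g^{(2)}-1=\sqrt\gamma\,\big[\tfrac14\delta(y-2t)+\tfrac14\delta(y+2t)-\tfrac12\delta(y)\big].\tag{10}
$$

These weights are the areas of the Airy waves and of the antibunching dip in Ref. [3]. They therefore survive the loss of the condensate. This is a statement about the distribution of atom counts, and it does not determine the fine structure of the waves.

For a *slow switch*, $\tau\sim1/\sqrt\gamma$, the shape of the ramp matters. During a linear ramp, (2) is solved by

$$
s_k=\frac{\sqrt\lambda}{k}\,\Gamma(\tfrac23)\Big(\frac{k\ell}{2}\Big)^{1/3}J_{2/3}(k\ell),\qquad \ell=\tfrac23t\sqrt\lambda,\quad k>0.\tag{11}
$$

The envelope of $s_k^2$ falls as $k^{-7/3}$. In a long gas this gives $D\propto\varepsilon\lambda\,y^{4/3}\ell^{-1/3}$ for $y\ll\ell$, followed by a plateau for $y>2\ell$.

Experiments readily reach these times. The peak heights estimated in Ref. [3] correspond to $\sqrt\gamma\approx0.08$ at $t\approx28$ for the Vienna setup, and to $\sqrt\gamma\approx0.18$ at $t\approx80$ for Palaiseau. The perturbative depletion would be about $1.1$ and $7$, while the plateau in (8) is about $0.3$ and $10^{-3}$. These figures are indicative only, since our result is asymptotic and omits the trap and the initial temperature.

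In summary, we have derived the phase coherence (4) and counting statistics (5) from the full Hamiltonian, through the loss of the condensate and for arbitrarily long gases. The switching must be slow on the healing time, but may be instantaneous on the scale of the decay. The proof is restricted to 1d and gives no rate of convergence. For $\tau=0$ it yields only (6) and (7). That quench excites energetic quasiparticles at a finite density, and showing that their stress also self-averages remains open.

## Appendix: Derivation of (A) and (B)

Let $\psi=\sqrt\varepsilon\,\hat\Psi$, and let a prime denote $\partial_x$. For a real weight $\phi(x)$ define

$$
\sigma(\phi)=\int\phi\,(\psi^\dagger\psi-1),\qquad j(\phi)=\int\phi\,{\rm Im}\,\psi^\dagger\psi',
$$

$$
K(\phi)=\frac1{2\varepsilon}\int\phi\,\psi'^\dagger\psi',\qquad V(\phi)=\frac1{2\varepsilon}\int\phi\,(\psi^{\dagger2}\psi^2-2\psi^\dagger\psi+1).
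$$

A subscript $I$ means that $\phi$ is the indicator of an interval $I$. Up to a constant, $\hat H=K+\lambda V$. Operators are understood as quadratic forms. The form domain $H^1$ is independent of time, and the state $\Omega$ evolves continuously in it [17]. The state is invariant under translations and reflection. Its mean values of $K$ and $V$ per unit length are called $\kappa$ and $\nu$.

*1. Energy bounds.* On an interval $I$ of length $M$, write $\hat\Psi=u_0/\sqrt M+u$, where $u=\sum_{p\ge1}u_p\sqrt{2/M}\cos(\pi px/M)$. Put $N_0=u_0^\dagger u_0$, $N_+=\sum_{p\ge1}u_p^\dagger u_p$, and $N_I=N_0+N_+$. Then $K_I=\sum_p(\pi^2p^2/2M^2)\,u_p^\dagger u_p$.

The operator $S=(N_0+1)^{-1/2}u_0$ has norm one. For $|s|\le1$, positivity of $O^\dagger O$ with $O=\psi^2-(1+s)S^2$ gives

$$
V_I-\frac{s\sigma_I-s^2M/2}{\varepsilon}\ge(1+s)\Big[{\rm Re}\,S^{\dagger2}\sum_{p\ge0}u_p^2-N_I\Big]\ge-2(2+M^2K_I).
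$$

The last step uses $S^{\dagger2}u_0^2=\sqrt{N_0(N_0-1)}\ge N_0-1$ and, for $p\geq1$, the Cauchy-Schwarz bound $2\,{\rm Re}\,S^{\dagger2}u_p^2\ge-p^2u_p^\dagger u_p-p^{-2}u_pu_p^\dagger$. Splitting $I$ into pieces shorter than $\sqrt{\eta/2}$, with $0<\eta\le1$, we obtain

$$
V_I\ge\frac{s\sigma_I-s^2M/2}{\varepsilon}-\eta K_I-C(1+M/\sqrt\eta).\tag{12}
$$

Choosing $s=\min(\sigma_I/M,1)$ in each sector of $N_I$ yields

$$
h_I:=K_I+V_I+C(1+M)\ge1+\tfrac12K_I+\frac1{2\varepsilon}\min\Big(\frac{\sigma_I^2}{M},|\sigma_I|\Big).\tag{13}
$$

Let $J$ be a subinterval of a unit interval $I$. Then $\pm O_J\le Ch_I$ for each of $O=K,\ V,\ \sigma/\sqrt\varepsilon,\ j/\sqrt\varepsilon$. For $V$, apply (12) to $J$ and to its complement in $I$. For $\sigma$, take $s=\pm\sqrt\varepsilon$. For $j$, use Cauchy-Schwarz.

Any inequality $\pm O\le Y$ implies $|\langle\Phi|O|\Phi'\rangle|^2\le\langle Y\rangle_\Phi\langle Y\rangle_{\Phi'}$. Writing $\phi$ on each unit interval as a superposition of steps, we get

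$$
|\langle\Phi|O(\phi)|\Phi'\rangle|\le C\big(\|\phi\|_1+\|\phi'\|_1\big)\tag{14}
$$

whenever both vectors have bounded $\langle h_I\rangle$ on all unit intervals.

The energy obeys $\frac{d}{dt}(\kappa+\lambda\nu)=\dot\lambda\nu$, with $\kappa(0)=0$ and $\nu(0)=-1/(2L)$. Hence

$$
\frac{\kappa+\lambda\nu}{\lambda}=-\frac1{2L}-\int_0^t\frac{\dot\lambda\,\kappa}{\lambda^2}\,dt'\le0.\tag{15}
$$

Together with (12), this gives $\kappa,|\nu|\le C$ at all times and for every $\tau$.

*2. Exact evolution.* Let $G=\sigma(a)+j(b)$, with smooth real $a(x,t)$ and $b(x,t)$. Up to a constant it is the one-body operator $\varepsilon\mathcal L$, where $\mathcal L=a-i(b\partial_x+b'/2)$. Therefore

$$
e^{-isG}\psi(x)e^{isG}=e^{i\vartheta(x)}\sqrt{X'(x)}\,\psi(X(x)).
$$

Here $X$ is the flow of $\varepsilon b$ for time $s$, and $\vartheta$ is the integral of $\varepsilon a$ along this flow.

Put $\Delta=\sqrt\varepsilon\,(\|a'\|_\infty+\|b'\|_\infty+\|b''\|_\infty)$. For bounded $\Delta$ and $|s|\le1$, the quantities $X'-1$, $X''$, $\vartheta'$ are $O(\sqrt\varepsilon\Delta)$. In $\Omega^s=e^{isG}\Omega$, the density of $K$ is then $\kappa+O(\Delta)$. That of $V$ is $X'^2\nu+(X'-1)^2/2\varepsilon=\nu+O(\Delta)$. Thus (14) applies to these vectors.

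The conservation laws are $\dot\sigma=-j'$ and $\partial_tj=-(\psi'^\dagger\psi'+\frac\lambda2\psi^{\dagger2}\psi^2-\frac14\sigma'')'$. With the stress $R=2K+\lambda V$, Duhamel's formula gives

$$
\frac{d}{dt}\langle e^{iG}\rangle=i\int_0^1\!ds\,\big\langle\Omega^{-s}\big|\,\sigma(\dot a+\lambda b'-\tfrac14b''')+j(\dot b+a')+\varepsilon R(b')\,\big|\Omega^{1-s}\big\rangle.\tag{16}
$$

No regularity beyond $H^1$ is needed. The commutator with $\hat H$ is obtained by differentiating the form of $e^{isG}\hat He^{-isG}$ in $s$, using the explicit change of variables above.

*3. Local limits.* Take any sequence $\varepsilon\to0$ of $N$-particle states, pure or mixed, with the symmetries of $\Omega$ and with bounded $\kappa,\nu$. The reduced state on $I$ commutes with $N_I$. Following Ref. [18], omit the constant mode and identify each sector with the subspace $N_+\le N_I$ of the Fock space of $u$. Label the sectors by $z=\sigma_I/\sqrt{\varepsilon M}$.

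On this Fock space $K_I$ has compact resolvent, and (13) makes the distribution of $z$ tight. Along a subsequence, the states therefore converge in trace norm when integrated against any bounded continuous function of $z$. A diagonal argument achieves this on all intervals $[-m,m]$, $m\in\mathbb N$. The limit has finite $\langle K_I+z^2\rangle$. We may assume that $\kappa$ and $\nu$ converge too.

Define $q=z/\sqrt M+u+u^\dagger$ and $w={\rm Im}\,u'$, so that $u'=q'/2+iw$. For fixed $a,b$ supported inside $I$, $G/\sqrt\varepsilon$ tends to $q(a)+w(b)$ on vectors with finitely many excitations in finitely many modes. These vectors form a core, so

$$
\langle e^{iG/\sqrt\varepsilon}\rangle\to\chi(a,b):=\langle e^{iq(a)+iw(b)}\rangle.
$$

The left side does not depend on $I$. The limits thus define one homogeneous state of $q$ and $w$ on the line, with $[q(a),w(b)]=-i\int ab'$.

Let $A_k$ and $B_k$ be the power spectra of $q$ and $w$, understood as measures. The uncertainty relation $\langle q(a)^2+w(b)^2\rangle\ge|\int ab'|$ implies, for any $\lambda\ge0$,

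$$
B_k+v_k^2A_k\ge\omega_k,\qquad v_k=\sqrt{\lambda+k^2/4},\qquad\omega_k=|k|v_k.\tag{17}
$$

Next we compare energies. Expanding the interaction gives exactly

$$
\begin{aligned}
V_I={}&\frac{z^2}2+\frac{\varepsilon}{2M}\big[2N_0N_+-N_+(N_+-1)-N_I\big]\\
&+{\rm Re}\Big[\frac\varepsilon Mu_0^{\dagger2}\!\int u^2+\frac{2\varepsilon}{\sqrt M}u_0^\dagger\!\int u^\dagger u^2\Big]+\frac\varepsilon2\int u^{\dagger2}u^2.
\end{aligned}
$$

For bounded $z$ and $N_+$ this converges, as a form on $H^1$, to $V^0=(z^2-1)/2+N_++{\rm Re}\int u^2=\frac12\int{:}q^2{:}$.

For $\mu>0$, (12) makes $Q=K_I+\mu V_I+C_{\mu,M}$ nonnegative. Hence $Q\ge\Pi Q+Q\Pi-\Pi Q\Pi$, where $\Pi$ is a finite-rank spectral projection of $K_I$ times a continuous cutoff in $z$. The mean of the right side converges. Letting $\Pi\to1$ afterwards shows that

$$
\lim\langle K_I+\mu V_I\rangle\ge\langle K_I+\mu V^0\rangle.\tag{18}
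$$

Call $\kappa_0,\nu_0$ the values of $K_I/M$ and $V^0/M$ in the limit state. Since $\mu$ is arbitrary, $\lim\kappa\ge\kappa_0$ and $\lim\nu\ge\nu_0$ separately. In terms of the spectra,

$$
\kappa_0=\int\frac{dk}{4\pi}\Big(B_k+\frac{k^2}4A_k-\frac{k^2}2\Big),\qquad\nu_0=\int\frac{dk}{4\pi}(A_k-1).
$$

These formulas follow by smoothing the fields and then removing the smoothing. That is legitimate because finite $\langle K_I+z^2\rangle$ puts the kernels $\langle u^\dagger u\rangle$, $\langle uu\rangle$, and $\langle zu\rangle$ in $H^1$. For the second kernel one uses $\sum_{p'}|\langle u_pu_{p'}\rangle|^2\le\langle u_p^\dagger u_p\rangle\langle N_++1\rangle$. Adding the two formulas,

$$
\kappa_0+\lambda\nu_0-E(\lambda)=\int\frac{dk}{4\pi}\big(B_k+v_k^2A_k-\omega_k\big),\tag{19}
$$

where

$$
E(\lambda)=\int\frac{dk}{4\pi}\Big(\omega_k-\frac{k^2}2-\lambda\Big)=-\frac{2\lambda^{3/2}}{3\pi}.
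$$

The argument for (18) did not use homogeneity, so it also applies to near-minimizers of $K_I+\mu V_I$. The ground energy of $K_I+\mu V^0$ is $-\mu/2+\frac12\sum(\omega_k-k^2/2-\mu)$, with $\omega_k$ taken at coupling $\mu$ and $k=\pi p/M$, $p\geq1$. The summand increases with $k$, so this energy is at least $ME(\mu)-\mu/2$. For fixed $M$ and small $\varepsilon$ it follows that

$$
K_I+\mu V_I\ge ME(\mu)-2\qquad\text{for all }0\le\mu\le2.\tag{20}
$$

The bound is uniform in $\mu$ because the ground energy is concave in $\mu$, so a fine finite grid of values suffices.

*4. The state left by a slow ramp.* Suppose $\tau\to\infty$. Average the state over any time window of length $\sqrt\tau$, and take a local limit along which $\lambda$ converges.

For fixed $a,b$, put $\tilde a=\lambda b'-b'''/4$ and $\tilde b=a'$, with the limiting $\lambda$. Apply (16) for $t\le t'\le t+\eta$ to the weights $[(a,b)-(t'-t)(\tilde a,\tilde b)]/\sqrt\varepsilon$. Here $\Delta$ is bounded. By (14), the linear terms are $O(\eta)+o(1)$ and the stress term is $O(\sqrt\varepsilon)$. Averaging $t$ over the window gives

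$$
\chi(a-\eta\tilde a,\,b-\eta\tilde b)-\chi(a,b)=O(\eta^2).
$$

Thus $\langle\{q(\tilde a)+w(\tilde b),\,e^{iq(a)+iw(b)}\}\rangle=0$. Scale $(a,b)$ towards zero and take the second-order term. Its part that is odd in $b$ states that $B_k=v_k^2A_k$ for $k\ne0$.

By (17), both spectra are then at least as large as their ground-state values $B_k=v_k^2A_k=\omega_k/2$. Therefore

$$
\lim\kappa\ge\kappa_0\ge E-\lambda\frac{dE}{d\lambda}=\frac{\lambda^{3/2}}{3\pi}.
$$

The sequence of windows was arbitrary, so this bound on the averaged $\kappa$ is uniform.

Insert it into (15) on the part of the ramp where $\lambda\ge\lambda_1>0$. There $\tau\dot\lambda/\lambda^2$ varies by $o(1)$ across a window. The result is $\kappa+\lambda\nu\le-\frac{2\lambda}{3\pi}(\sqrt\lambda-\sqrt{\lambda_1})+o(1)$. For $\lambda<\lambda_1$ the same inequality follows directly from (15). Since $\lambda_1$ is arbitrary,

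$$
\kappa+\lambda\nu\le E(\lambda)+o(1)\qquad\text{uniformly in }t.\tag{21}
$$

Now take a local limit along any sequence of times, without averaging. Equations (17)–(19) and (21) force

$$
\kappa\to\kappa_0,\qquad B_k+v_k^2A_k=\omega_k.\tag{22}
$$

The second equality says that the Bogoliubov operators $v_kq_k+{\rm sgn}(k)w_k$ annihilate the state, and that $u'$ has no weight at $k=0$. So $u'$ has the Gaussian ground-state statistics, with occupations

$$
n_k=\frac{k^2/2+\lambda-\omega_k}{2\omega_k}\le\frac1{2|k|}.\tag{23}
$$

The first part of (22) says that no kinetic energy is lost in the limit. Hence the mean of any fixed observable on the Fock space of $u$ that is bounded by a multiple of $K_I+1$ also converges.

*5. Propagation of long waves.* Let $r=\varepsilon^{-2/5}$, and let $b_y$ be the indicator of $[0,y]$ convolved with a smooth bump of width $r$. At the final time $t$ take $(a,b)=(0,\zeta b_y)$ with fixed real $\zeta$, or $(a,b)=(W(\varepsilon x),0)$. The $m$th derivatives of these data are $O(r^{-m})$ in the supremum norm and, for $m\ge1$, $O(r^{1-m})$ in $L^1$.

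Solve $\dot a=-\lambda b'$, $\dot b=-a'$ backwards in time. The combinations $f_\pm=a\pm\sqrt\lambda\,b$ obey

$$
(\partial_t\pm\sqrt\lambda\,\partial_x)f_\pm=\frac{\dot\lambda}{4\lambda}(f_\pm-f_\mp).
$$

Run backwards, this is transport at speed at most one, together with averaging between $f_+$ and $f_-$. It increases neither $\|f_+\|_1+\|f_-\|_1$ nor $\max\|f_\pm\|_\infty$, and the same holds for derivatives.

Consequently the supports have length $O(1/\varepsilon)$, and $a$ keeps the bounds of the final data. At time $t'$, $b$ keeps them up to a factor $\sqrt{\lambda(t)/\lambda(t')}$ for the first data and $1/\sqrt{\lambda(t')}$ for the second. Since $\Lambda'(0)>0$, the time integrals of these factors are at most $Ct$ and $C/\varepsilon$. Integrating $\dot b=-a'$ shows that the factor can also be replaced by $C/(\varepsilon r)$. In particular $\Delta=O(\varepsilon^{3/10})$.

Two terms remain in (16). By (14), the dispersive term $\sigma(b''')$ contributes $O(\varepsilon^{-1/2}r^{-2})=O(\varepsilon^{3/10})$ after time integration. For the first data, the stress contributes at most $C|\zeta|\varepsilon t$, for every $\tau$.

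When $\tau\to\infty$, the stress term vanishes for both sets of data. To see this, set $Y_I=K_I+\lambda V_I-ME(\lambda)+2\ge0$. Use (20) at $\mu=\lambda/(1\mp s)$, with $0<s\le\frac12$, and multiply by $1\mp s$. This gives

$$
\pm\big(K_I+\tfrac12ME\big)\le Y_I/s+CsM+2,
$$

and, since $R_I=K_I+Y_I+ME-2$,

$$
\pm\big(R_I-\tfrac12ME\big)\le2Y_I/s+C(sM+1).\tag{24}
$$

By (21) and step 2, $\langle Y_I\rangle\le2+o(1)$ in both vectors in (16). With $s=M^{-1/2}$, the matrix elements of $R_I/M-E/2$ are at most $CM^{-1/2}$.

Replace $b'$ by its running average over length $M$. By (14), the integrated error is $O(M/r)$. The constant $E/2$ drops out because $\int b'=0$. The integrated stress term is thus at most $CM^{-1/2}+o(1)$, and $M$ is arbitrary.

It remains to evaluate $\langle e^{iG}\rangle$ at time zero. It equals $e^{-i\int a}\,[L^{-1}\int e^{i\varepsilon\mathcal L}1]^N$. The bounds above give $\|\mathcal L1\|_2=O(\varepsilon^{-1/2})$ and $\|\mathcal L^21\|_2=O(\varepsilon^{-1})$. Expanding to second order therefore changes the logarithm by at most $C\varepsilon^2\|\mathcal L1\|_2\|\mathcal L^21\|_2=o(1)$. With $\bar a$ the spatial mean of $a$,

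$$
\ln\langle e^{iG}\rangle_{t=0}=-\frac\varepsilon2\int\Big[(a-\bar a)^2+\frac{b'^2}4\Big]+o(1).
$$

The $b'$ term is $O(\varepsilon^{1/5})$. By (2), the Fourier transforms satisfy $a_k(0)=c_k(t)a_k(t)+iks_k(t)b_k(t)$. This proves (5).

For the first data, the smoothing of the edges changes the exponent by $O(\varepsilon r)$, because $|ks_k|\le1$. Hence

$$
\big|\langle e^{i\zeta j(b_y)}\rangle-e^{-\zeta^2D}\big|\le\begin{cases}o(1)&\text{if }\tau\to\infty,\\ C|\zeta|\varepsilon t+o(1)&\text{for every }\tau.\end{cases}\tag{25}
$$

*6. From current to phase.* Let $F_l$ be convolution with a smooth, even, nonnegative bump of width $l$ and unit integral. Then $(1-F_l)\varphi=d_l*\varphi'$, where $d_l$ is odd, supported within the same width, and $\|d_l\|_1\le l$. For any field $\varphi$, with $\tilde\varphi=F_l\varphi$,

$$
{\rm Im}\,\varphi^\dagger\varphi'-{\rm Im}\,\tilde\varphi^\dagger\tilde\varphi'={\rm Im}\,(d_l*\varphi')^\dagger(\varphi'+\tilde\varphi')+\partial_x\,{\rm Im}\,\tilde\varphi^\dagger(d_l*\varphi').\tag{26}
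$$

We use this at a small scale $\delta\le1$ and at a large scale $M\ge2$. Below, $J$ is the support of $b_y$ enlarged by a fixed margin, so $\varepsilon|J|=\varepsilon y+o(1)$.

(a) Let $j=j(b_y)$, and let $j_\delta$ be the same operator with $\psi$ replaced by $F_\delta\psi$. It is the one-body operator $\varepsilon\mathcal C$, where $\mathcal C=F_\delta\mathcal LF_\delta$ with $(a,b)=(0,b_y)$.

The operators $\mathcal C$ and $\partial_x\mathcal C$ are supported in $J$ and have norm at most $C_\delta$. Conjugation by $e^{is\zeta j_\delta}$ therefore adds to $\psi(x)\Omega$ and $\psi'(x)\Omega$ terms whose squared norm, integrated over $x$, is $O(\varepsilon^2|J|)$. So $\int_J\|\psi'\Phi\|^2\le C\varepsilon|J|$ for $\Phi=e^{is\zeta j_\delta}\Omega$, as it is for $\Phi=e^{is\zeta j}\Omega$ by step 2.

Insert (26) in Duhamel's formula between these vectors. The total derivative falls on $b_y$ and gives $O(\sqrt\varepsilon)$. The other term gives

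$$
|\langle e^{i\zeta j}\rangle-\langle e^{i\zeta j_\delta}\rangle|\le C\delta|\zeta|\varepsilon y+o(1).\tag{27}
$$

(b) Add an auxiliary field $\psi_{\rm a}$ in its vacuum, normalized like $\psi$, as in heterodyne detection [19]. The operators $\alpha=F_\delta(\psi+\psi_{\rm a}^\dagger)$ commute with each other and with their adjoints. They form a smooth classical random field, whose averages we denote by $\mathbb E$. Define $\Theta=\int b_y\,{\rm Im}\,\alpha^*\alpha'$.

The kernel of $\mathcal C$ is Hermitian and imaginary, so its trace vanishes. On the auxiliary vacuum, $\Theta-j_\delta$ then acts as $\psi^\dagger\mathcal C\psi_{\rm a}^\dagger$. On $\Omega$, the squared norm of this term is

$$
\varepsilon\int\|(\mathcal C\psi)(x)\Omega\|^2dx+\varepsilon^2\,{\rm Tr}\,\mathcal C^2\le C_\delta\,\varepsilon\,(\varepsilon|J|+1/r)=O(\varepsilon).
$$

It is the same on $e^{is\zeta j_\delta}\Omega$, since $\mathcal C^2$ commutes with $\mathcal C$. Duhamel's formula gives

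$$
\langle e^{i\zeta j_\delta}\rangle=\mathbb E\,e^{i\zeta\Theta}+O(\sqrt\varepsilon).\tag{28}
$$

(c) Put $\beta=F_M\alpha$ and $\Theta_M=\int b_y\,{\rm Im}\,\beta^*\beta'$. By (26), $\Theta-\Theta_M$ equals $\int b_yP$ up to a term of mean modulus $O(\sqrt\varepsilon)$, where

$$
P={\rm Im}\,(d_M*\alpha')^*(\alpha'+\beta').
$$

For every $\tau$, the bound on $\kappa$ gives $\mathbb E|P|\le C_{\delta,M}\,\varepsilon$.

When $\tau\to\infty$, replace $P$ by its running average $\bar P$ over a length $M'$. This changes $\int b_yP$ by $O(M'\varepsilon)$ in mean modulus. The quantity $\mathbb E|\bar P|/\varepsilon$ involves only $u'$ on a fixed interval $I$. It is the mean of an $\varepsilon$-independent observable that conserves $N_+$ and is bounded by a multiple of $K_I+1$. By step 4 it converges to its ground-state value.

In the ground state, $\alpha'/\sqrt\varepsilon$ is a stationary Gaussian field with a bounded, rapidly decaying spectrum. Reflection symmetry gives $\mathbb EP=0$, and Wick's theorem gives $\bar P/\varepsilon$ a variance $O(1/M')$. Since $M'$ is arbitrary,

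$$
\mathbb E|\Theta-\Theta_M|\le\begin{cases}o(1)&\text{if }\tau\to\infty,\\ C_{\delta,M}\,\varepsilon y+o(1)&\text{for every }\tau.\end{cases}\tag{29}
$$

(d) To control $|\beta|$, let $\beta_0(x)$ be the average of $\psi+\psi_{\rm a}^\dagger$ over the unit interval $I$ centered at $x$. Given $N_0$, the variable $|\beta_0|^2/\varepsilon$ has a gamma distribution with mean and variance $N_0+1$. Also $\varepsilon N_0=1+\sigma_I-\varepsilon N_+$. With (13), these facts give

$$
\mathbb E(|\beta_0|-1)^2\le C\big\langle\varepsilon+\varepsilon N_++\min(\sigma_I^2,|\sigma_I|)\big\rangle\le C\varepsilon.
$$

The fields $\beta'$ and $\beta-\beta_0$ do not contain the constant mode of a surrounding interval. Their second moments are thus at most $C_M\varepsilon$ for every $\tau$. When $\tau\to\infty$, these moments are found by integrating their filters against $\varepsilon(n_k+1)$. Then (23) gives

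$$
\mathbb E|\beta'|^2\le\varepsilon\,[CM^{-2}+o(1)],\qquad\mathbb E(|\beta|-1)^2\le\varepsilon\,[C\ln M+o(1)].
$$

Therefore $Z=\int_J\big||\beta|-1\big|\,|\beta'|\,dx$ satisfies

$$
\mathbb EZ\le\begin{cases}C\varepsilon y\sqrt{\ln M}/M+o(1)&\text{if }\tau\to\infty,\\ C_M\,\varepsilon y+o(1)&\text{for every }\tau.\end{cases}\tag{30}
$$

The variation of $(|\beta|-1)^2/2$ over $J$ is at most $Z$. If $\big||\beta(0)|-1\big|\le\frac14$ and $Z<\frac3{32}$, then $\frac12<|\beta|<\frac32$ throughout $J$, and there is no phase slip. These conditions fail with probability at most $C\,\mathbb EZ+O(\varepsilon)$.

When they hold, $\beta=|\beta|e^{i\theta}$ with smooth $\theta$, and $\Theta_M=\int b_y|\beta|^2\theta'$. This differs from $\int b_y\theta'$ by at most $3Z$. The latter differs from $\theta_y:=\theta(y)-\theta(0)$ by at most twice the integral of $|\beta'|$ over the two edges, whose mean is $O(r\sqrt\varepsilon)=O(\varepsilon^{1/10})$. On the exceptional event let $\theta$ be any argument of $\beta$. Altogether,

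$$
\mathbb E|e^{i\Theta_M}-e^{i\theta_y}|\le C\,\mathbb EZ+o(1).\tag{31}
$$

Finally, smoothing changes $\psi(x)\Omega$ by $O(\sqrt\varepsilon)$, the auxiliary field adds $O(\varepsilon)$ to correlations, and $|\beta|=1+O(\sqrt\varepsilon)$ in mean square. Hence

$$
g^{(1)}(y,t)=\mathbb E\,\beta^*(0)\beta(y)+o(1)=\mathbb E\,e^{i\theta_y}+o(1).\tag{32}
$$

*7. Completion.* For $\tau\to\infty$, Eqs. (25) and (27)–(32) with $\zeta=1$ give

$$
|g^{(1)}-e^{-D}|\le C\varepsilon y\,\big(\delta+\sqrt{\ln M}/M\big)+o(1).
$$

Letting $M\to\infty$ and $\delta\to0$ proves (4) and completes (A). For arbitrary $\tau$, the same equations with $\delta=1$ and $M=2$ prove (6), and hence the upper bound in (7).

For the lower bound take $\tau=0$ and $y=2t$, so that $D=\varepsilon t/2$ once $\varepsilon t\le\frac14$. The estimates above read

$$
|\mathbb E\,e^{i\zeta\Theta}-e^{-\zeta^2\varepsilon t/2}|\le C|\zeta|\varepsilon t+o(1),\qquad\mathbb E|e^{i\theta_y}-e^{i\Theta}|\le C\varepsilon t+o(1).
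$$

Choose $\zeta$ proportional to $(\varepsilon t)^{-1/2}$. In the iterated limit of (B), the first estimate shows that $\Theta/\sqrt{\varepsilon t}$ tends in law to a standard normal variable. By the second, so does $(e^{i\theta_y}-1)/(i\sqrt{\varepsilon t})$. Since $g^{(1)}$ is real, (32) gives $2(1-g^{(1)})=\mathbb E|e^{i\theta_y}-1|^2+o(1)$. Fatou's lemma now yields the lower bound in (7). ∎
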